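\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{fact}{Fact}
\newtheorem{rem}{Remark}
\newtheorem{definiti}{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ins}{\operatorname{in}}

\begin{document}

\title{Epigraphical Stability and the Four-Objective Threshold\\
for Small Approximate Pareto Sets\\
in Multiobjective Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine for how many objectives a smallest approximate Pareto set can be found in polynomial time up to a constant factor, when some loss of accuracy is allowed. Constant factors were known for two and three objectives, and a logarithmic factor for every fixed number of them. We obtain a constant factor for four objectives with an arbitrarily small loss of accuracy. For five objectives we prove that no constant factor is possible unless $\mathrm{P}=\mathrm{NP}$, whatever constant loss of accuracy is allowed. This holds even for explicitly listed outcomes and for multiobjective linear programs. The same threshold governs the dual problem of choosing the best $k$ points. The lower bound rests on the stability of an epigraphical Pareto front mapping under right-hand side perturbations, which lets us transfer covering problems to the plane. As a by-product, covering points by axis-parallel rectangles is NP-hard to approximate within any constant.
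\end{abstract}

\section{Introduction and Overview}\label{intro}

This paper is motivated by the task of describing, by as few points as possible, the Pareto front of the \emph{multiobjective optimization problem}
\begin{equation}\label{MOP}
\begin{tabular}{ccc}
$MOP:$ & minimize & $\big(f_1(x),\ldots,f_q(x)\big)$\\
& subject to & $x\in X$,
\end{tabular}
\end{equation}
where the number $q$ of objectives is fixed and the objectives are positive. Let $Y\subset(0,\infty)^q$ be the \emph{outcome set} of \eqref{MOP}. Given $\rho\ge1$, we say that $y$ \emph{$\rho$-covers} $y'$ if $y\le\rho y'$ componentwise. A finite set $S\subset Y$ is a \emph{$\rho$-cover} of $Y$, respectively a \emph{convex $\rho$-cover} of $Y$, if
\[
\rho Y\subset S+\R^q_+,\qquad\text{respectively}\qquad \rho Y\subset\conv S+\R^q_+ .
\]
For $\rho=1+\varepsilon$ these are the $\varepsilon$-Pareto sets of \cite{PY} and the $\varepsilon$-convex Pareto sets of \cite{DY08}. Their least cardinalities are denoted by $N_\rho(Y)$ and $N^c_\rho(Y)$. For finite $Y$ we clearly have
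\begin{equation}\label{chain}
N^c_\rho(\conv Y)\le N^c_\rho(Y)\le N_\rho(Y).
\end{equation}

Papadimitriou and Yannakakis \cite{PY} showed that covers of any prescribed accuracy are computable in polynomial time for many problems, among them multiobjective linear programs, shortest paths, and spanning trees. Such covers may be far larger than necessary. This leads to two questions.

\medskip
\noindent\textbf{(Q1)} For fixed $\rho'>\rho>1$, can a $\rho'$-cover with $O(N_\rho(Y))$ points be computed in polynomial time?

\smallskip
\noindent\textbf{(Q2)} Let $\rho_k(Y)$ be the best ratio attainable with $k$ points. Can $k$ points attaining the ratio $\rho_k(Y)^{O(1)}$ be computed in polynomial time?

\medskip
Vassilvitskii and Yannakakis \cite{VY} obtained the factor $3$ for $q=2$ without any loss of accuracy, and the factor $4$ for $q=3$ when $\rho'>\rho^2$. Koltun and Papadimitriou \cite{KP} proved that computing $N_\rho(Y)$ exactly for an explicit list $Y$ is NP-hard when $q=3$. The best general bounds known to us are due to Diakonikolas and Yannakakis \cite{DY09}. They answered both questions affirmatively for $q=3$. For every fixed $q$ they obtained the factor $O(\log N_\rho(Y))$ in (Q1) and the exponent $O(\log^*k)$ in (Q2). Convex covers are treated in \cite{DY08}, and the area is surveyed in \cite{HRT}. These works leave (Q1) and (Q2) open for every fixed $q\ge4$. Their lower bounds either let $q$ grow with the input, or keep $\rho'=\rho$, or exclude only particular constants.

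The \emph{main contribution} of this paper is the answer to both questions for all $q$.

\begin{itemize}
\item For $q\le4$ both answers are positive; see Theorems~\ref{four} and \ref{dual}.
\item For $q\ge5$ both answers are negative unless $\mathrm P=\mathrm{NP}$. More precisely, for all constants $\rho'\ge\rho>1$ and $K\ge1$, it is NP-hard to distinguish $N_\rho(Y)\le k$ from $N^c_{\rho'}(\conv Y)>Kk$; see Theorem~\ref{five}. This covers explicit lists as well as multiobjective linear programs.
\end{itemize}

On the way we prove that covering points in the plane by a minimum number of given axis-parallel rectangles is NP-hard to approximate within every constant (Corollary~\ref{rect}). The strongest earlier lower bound for this problem that we know of is APX-hardness; see \cite{CG}.

One step of our lower bound resembles the stability analysis of linear multiobjective problems by C\'anovas, L\'opez, Mordukhovich and Parra \cite{CLMP}. They add the ordering cone to the Pareto front, which produces an \emph{epigraphical multifunction} with convex graph. They then scalarize over the convex hull of the objectives and read off the effect of right-hand side (RHS) perturbations from subgradients. In this way the feasible set is observed only in the directions of the objectives. We state our step in their terms, for an auxiliary linear problem whose objectives are the masses of all product sets. Its RHS can be replaced by a very sparse one while the epigraphical Pareto front barely grows. Many such sparse right-hand sides have disjoint supports, and this leaves enough room to draw an arbitrary covering problem of bounded degree in the plane.

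Several ingredients have known origins. The stability estimate, Theorem~\ref{stab}, is a one-sided form of the dense model theorem of Green and Tao \cite{GT}. Its proof by separation and polynomial approximation follows Gowers \cite{Go} and Reingold et al.\ \cite{RTTV}, with product sets as in Zhao \cite{Zh}, and we claim no novelty for it. Rectangles of many aspect ratios indexed by digit strings were used by Pach and Tardos \cite{PT} to bound the size of $\varepsilon$-nets from below. Stacking covering instances with rapidly growing parameters is the method of Chuzhoy et al.\ \cite{Ch} for the asymmetric $k$-center problem. Thinning by expander walks is in the spirit of \cite{INW,RV}. What is new in the lower bound is the planar lifting of Section~\ref{lift}, which preserves the gap of a covering instance and can be iterated inside the same plane.

Section~\ref{prelim} collects the three results that we quote and derives a hard family of hypergraphs. Section~\ref{stability} contains the stability estimate, and Section~\ref{lift} the lifting. These are combined in Section~\ref{hard} to treat five or more objectives. Section~\ref{algo} gives the algorithms for four objectives, and Section~\ref{conc} lists what remains open.

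We write $[n]:=\{1,\ldots,n\}$ and $s_+:=\max\{s,0\}$. The symbol $\one$ denotes a function or vector identically equal to one. A \emph{list} is a finite indexed family, so repetitions are allowed and are counted in cardinalities and averages. For $x=(x_1,\ldots,x_L)$ we put $x_{<i}:=(x_1,\ldots,x_{i-1})$, and similarly $x_{\le i}$, $x_{>i}$, $x_{\ge i}$. All numerical inputs are rational and written in binary.

\section{Preliminaries and First Results}\label{prelim}

The first quoted result is the hardness of label cover with bounded degrees. It follows from the PCP theorem \cite{ALMSS} and parallel repetition \cite{Raz}, applied to the regular formulas of \cite{Fe}.

\begin{fact}\label{LC}
For every $\delta>0$ there are an integer $M$ and a polynomial-time algorithm that transforms a 3CNF formula $\varphi$ into a bipartite graph with sides $W_1,W_2$ and maps $\pi_e\colon[M]\to[M]$ indexed by its edges. All degrees are at most $M$, and all vertices of $W_1$ have the same positive degree. Say that a labeling $\sigma\colon W_1\cup W_2\to[M]$ satisfies the edge $e=uw$, with $u\in W_1$ and $w\in W_2$, if $\pi_e(\sigma(u))=\sigma(w)$. If $\varphi$ is satisfiable, some labeling satisfies all edges. Otherwise every labeling satisfies at most a fraction $\delta$ of them.
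\end{fact}

The second one is obtained from the explicit expanders of every order in \cite[Lemma~2.1]{Di} by adding loops and taking a power.

\begin{fact}\label{exp}
For every $\eta>0$ there is an integer $\Delta$ such that, given $D\ge1$, one can construct in time polynomial in $D$ a $\Delta$-regular multigraph on $D$ vertices whose transition matrix $P$ satisfies $\|P-J\|\le\eta$. Here all entries of $J$ equal $1/D$, and the norm is the Euclidean operator norm.
\end{fact}

The third one provides nets of linear size for half-spaces in $\R^3$; see \cite{MSW,Ma}, and \cite{BG} for the weighted form.

\begin{fact}\label{net}
There are an absolute constant $c_0$ and a polynomial-time algorithm with the following property. Given a finite set $Z\subset\R^3$, weights $\mu\ge0$ on $Z$, and $\theta>0$, it returns at most $c_0\mu(Z)/\theta$ points of $Z$ that meet every closed half-space of weight at least $\theta$.
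\end{fact}

A hypergraph $(V,E)$ will be called \emph{$L$-layered} if $1\le|E|\le L|V|$, its hyperedges are nonempty, and it comes with a partition $V=V_1\cup\cdots\cup V_L$ such that each hyperedge meets each $V_i$ at most once. Some parts may be empty. A \emph{transversal} is a set of vertices meeting all hyperedges. For $U\subset V$, let $\ins(U)$ be the fraction of hyperedges contained in $U$.

The next lemma is a variant of the hardness of hypergraph vertex cover \cite{DGKR}. We need bounded degrees but no particular bound on the size of the hyperedges, and this allows a short proof.

\begin{lem}\label{hyper}
For every $\alpha\in(0,1)$ there are an integer $L$ and a polynomial-time algorithm that transforms a 3CNF formula $\varphi$ into an $L$-layered hypergraph $(V,E)$ such that:

\textbf{(i)} If $\varphi$ is satisfiable, there is a transversal with at most $\alpha|V|$ vertices.

\textbf{(ii)} If $\varphi$ is unsatisfiable, then
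\[
\ins(U)\ge\frac1L\Big(\frac{|U|}{|V|}-\alpha\Big)\quad\text{for all }U\subset V.
\]
\end{lem}

\begin{proof}
Put $m:=\lceil1/\alpha\rceil$ and $t:=m\ln(2/\alpha)$, and apply Fact~\ref{LC} with $\delta<\alpha/(2t^2)$. Let $V:=W_1\times[m]^M$. For a nonempty set $Z\subset[m]^M$ define
\[
\Lambda(Z):=\{a\in[M]\mid z_a\ne1\text{ for all }z\in Z\}.
\]
Take two edges $e=uw$ and $e'=u'w$, possibly equal, and nonempty sets $Z,Z'\subset[m]^M$. We declare $(\{u\}\times Z)\cup(\{u'\}\times Z')$ a hyperedge whenever
\begin{equation}\label{disj}
\pi_e(\Lambda(Z))\cap\pi_{e'}(\Lambda(Z'))=\emptyset .
\end{equation}
Hyperedges exist because $\Lambda([m]^M)=\emptyset$. Their sizes and the degrees of the vertices are bounded in terms of $\alpha$. Hence greedy coloring makes the hypergraph $L$-layered for some $L$ depending only on $\alpha$.

If $\sigma$ satisfies all edges, consider the $|V|/m$ vertices $(u,z)$ with $z_{\sigma(u)}=1$. A hyperedge avoiding them would have $\sigma(u)\in\Lambda(Z)$ and $\sigma(u')\in\Lambda(Z')$. Then $\sigma(w)$ would lie in the intersection \eqref{disj}. This proves (i).

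Suppose next that $U\subset V$ contains no hyperedge and that $|U|>\alpha|V|$. Call $u\in W_1$ \emph{heavy} if $Z_u:=\{z\mid(u,z)\in U\}$ has density at least $\alpha/2$ in $[m]^M$. At least a fraction $\alpha/2$ of $W_1$ is heavy. For heavy $u$ we have $(1-1/m)^{|\Lambda(Z_u)|}\ge\alpha/2$, and so $|\Lambda(Z_u)|\le t$. Moreover, \eqref{disj} fails for $Z_u$ and $Z_{u'}$ whenever $u,u'$ are heavy neighbors of the same $w$. The case $e=e'$ shows that $\Lambda(Z_u)\ne\emptyset$.

Label each heavy $u$ by a uniform element of $\Lambda(Z_u)$. For each $w$ having a heavy neighbor, fix an edge $e'=u'w$ with $u'$ heavy and label $w$ by a uniform element of $\pi_{e'}(\Lambda(Z_{u'}))$. Make these choices independently, and label the other vertices arbitrarily. Every edge at a heavy vertex is satisfied with probability at least $t^{-2}$. Thus some labeling satisfies a fraction at least $\alpha/(2t^2)>\delta$ of the edges, and $\varphi$ is satisfiable.

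Finally, let $\varphi$ be unsatisfiable and let $U\subset V$ be arbitrary. Deleting one vertex from each hyperedge inside $U$ leaves at most $\alpha|V|$ vertices. So $U$ contains at least $|U|-\alpha|V|$ hyperedges, and (ii) follows from $|E|\le L|V|$.
\end{proof}

\section{Stability Analysis of Epigraphical Pareto Fronts}\label{stability}

Let $\Gamma$ be a nonempty finite set. For real functions on $\Gamma\times\Gamma$, denote by $\langle f,g\rangle$ the average of $fg$. Let $c_1,\ldots,c_r$ be the indicator functions of all product sets $X_1\times X_2\subset\Gamma\times\Gamma$, and put
\[
C:=\conv\{c_1,\ldots,c_r\},\qquad \|f\|_{\square}:=\max_{j}|\langle c_j,f\rangle| .
\]
The set $C$ contains $\one$ and is closed under pointwise products. It also contains every function $\phi(x)\psi(y)$ with $\phi,\psi\colon\Gamma\to[0,1]$, since $\phi$ and $\psi$ are convex combinations of indicator functions.

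Fix $m\in[0,1]$ and consider the multiobjective linear program
\[
\begin{tabular}{ccc}
$MLP(b):$ & minimize & $\big(\langle c_1,f\rangle,\ldots,\langle c_r,f\rangle\big)$\\
& subject to & $f\in\mathcal F(b):=\{f\mid 0\le f\le b,\ \langle\one,f\rangle=m\}$,
\end{tabular}
\]
parameterized by the RHS $b\colon\Gamma\times\Gamma\to\R_+$. This problem is used only in the analysis and is never solved. Since $\mathcal F(b)$ is compact, its epigraphical Pareto front mapping in the sense of \cite{CLMP} is
\[
\mathcal E(b)=\big\{\big(\langle c_j,f\rangle\big)_{j\in[r]}\ \big|\ f\in\mathcal F(b)\big\}+\R^r_+ .
\]
For $c\in C$, let $\vartheta_c(b):=\inf\{\langle c,f\rangle\mid f\in\mathcal F(b)\}$. We begin by finding a subgradient of this scalarization at the nominal parameter $\one$.

\begin{lem}\label{subgr}
For every $c\in C$ there is $\tau\in[0,1]$ such that
\[
\vartheta_c(b)\ge\vartheta_c(\one)-\langle(\tau-c)_+,b-\one\rangle\quad\text{for all }b\ge0 .
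\]
\end{lem}

\begin{proof}
Let $\tau$ be the least value of $c$ for which $\{c\le\tau\}$ has density at least $m$. Then some $g\in\mathcal F(\one)$ equals $1$ on $\{c<\tau\}$ and $0$ on $\{c>\tau\}$. Therefore
\[
\vartheta_c(\one)\le\langle c,g\rangle=\tau m-\langle(\tau-c)_+,\one\rangle .
\]
On the other hand, each $f\in\mathcal F(b)$ satisfies
\[
\langle c,f\rangle=\tau m-\langle\tau-c,f\rangle\ge\tau m-\langle(\tau-c)_+,b\rangle .
\]
The claim follows by subtraction.
\end{proof}

\begin{theo}\label{stab}
Let $b\ge0$ satisfy $\langle\one,b\rangle=1$, and suppose that $\eta\ge n^{-1/2}+3^n\|b-\one\|_\square$ for some integer $n\ge1$. Then for every $m\in[0,1]$ we have
\begin{equation}\label{incl}
\mathcal E(b)+\eta\one\subset\mathcal E(\one).
\end{equation}
Consequently, for every $f$ with $0\le f\le b$ there is $\overline f$ with $0\le\overline f\le\one$ such that
\begin{equation}\label{model}
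\langle\one,\overline f\rangle=\langle\one,f\rangle\quad\text{and}\quad\langle c,\overline f\rangle\le\langle c,f\rangle+\eta\ \text{ for all }c\in C.
\end{equation}
\end{theo}

\begin{proof}
The set $\mathcal E(\one)$ is nonempty, closed, convex, and invariant under adding $\R^r_+$. If \eqref{incl} fails, a separating functional therefore has nonnegative coefficients, which we normalize to sum to one. This gives $c\in C$ with $\vartheta_c(b)+\eta<\vartheta_c(\one)$. By Lemma~\ref{subgr},
\begin{equation}\label{contra}
\langle\psi(c),b-\one\rangle>\eta,\quad\text{where }\psi(s):=(\tau-s)_+ .
\end{equation}

Consider the Bernstein polynomial $Q(s):=\sum_{i=0}^n\psi(i/n)\binom ni s^i(1-s)^{n-i}$. Since $\psi$ is $1$-Lipschitz, we have $|\psi(s)-Q(s)|\le\sqrt{s(1-s)/n}\le\frac12n^{-1/2}$ on $[0,1]$. The absolute values of the coefficients of $Q$ sum to at most $\sum_i\binom ni2^{n-i}=3^n$. All powers of $c$ belong to $C$, and the average of $|b-\one|$ is at most $2$. Hence
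\[
\langle\psi(c),b-\one\rangle\le n^{-1/2}+3^n\|b-\one\|_\square\le\eta,
\]
which contradicts \eqref{contra}. To obtain \eqref{model}, apply \eqref{incl} with $m:=\langle\one,f\rangle$.
\end{proof}

\begin{rem}\rm
In \cite{CLMP} the parameter carries the supremum norm. The right-hand sides used below are supported on small sets, so they are far from $\one$ in that norm. They are close to $\one$ only when tested against the subgradients of Lemma~\ref{subgr}, and this is all that the epigraphical front requires.
\end{rem}

\section{Planar Lifting of Covering Problems}\label{lift}

Our aim here is to draw a layered hypergraph on top of a given nested family of rectangles. The following class of families is closed under this operation.

\begin{definiti}
A \textsc{grid} is a finite abelian group $G$ with two linear orders, called horizontal and vertical. A \textsc{box} is a nonempty set $I_1\times I_2\subset G\times G$ such that every translate of $I_1$ is a horizontal interval and $I_2$ is a vertical interval. One-point boxes are called \textsc{cells}.

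A \textsc{tower} of height $h$ on $G$ is a sequence $(\cR_1,\ldots,\cR_h)$ of nonempty lists of boxes with two properties:

\textbf{(T1)} For $j<h$, each member of $\cR_{j+1}$ is contained in a member of $\cR_j$.

\textbf{(T2)} There is a list $A$ of elements of $G$ such that $\cR_h$ is the list of the cells $(y+a,y)$ with $y\in G$ and $a\in A$.
\end{definiti}

No compatibility of the orders with the group operation is assumed. Numbering $G$ along each order turns boxes into axis-parallel rectangles. Grids and towers are always given by listing their elements.

A \emph{ladder} of a tower consists of sublists $\cS_j\subset\cR_j$, $1\le j<h$, such that each member of $\cR_{j+1}$ is contained in a member of $\cS_j$. Its \emph{size} is $\sum_j|\cS_j|$. For a sublist $\cS\subset\cR_1$, we denote by $u(\cS)$ the fraction of the members of $\cR_h$ that lie in no member of $\cS$.

Fix constants $L\ge1$ and $\eta>0$, and let $\Delta$ be as in Fact~\ref{exp}. Given a tower $(\cR_1,\ldots,\cR_h)$ on $G$ with list $A$, and an $L$-layered hypergraph $(V,E)$, we construct a tower $(\cR'_1,\ldots,\cR'_{h+1})$ in three steps.

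\medskip
\emph{Step}~1: \emph{sparse right-hand sides.} The \emph{labels} are the vertices in $V$ and one additional symbol $*$. Put $n:=\lceil4/\eta^2\rceil$, and let $p$ be the least odd prime with
\[
p\ge(|V|+1)|G|\quad\text{and}\quad 3^np^{-1/2}\le\eta/2 .
\]
Choose an injection $\kappa\colon(V\cup\{*\})\times G\to\Z_p$, and set
\[
\Gamma:=\Z_p^2\times G,\qquad\Theta:=\Z_p\times G\times A .
\]
For a label $\ell$ and an index $t=(z,g,a)\in\Theta$ define
\begin{equation}\label{sl}
s_\ell(t):=\big(z,\ z^2+\kappa(\ell,g),\ a+g\big)\in\Gamma ,
\end{equation}
and for $x,y\in\Gamma$ put
\[
b_\ell(x,y):=\frac{|\Gamma|}{|\Theta|}\,\big|\{t\in\Theta\mid s_\ell(t)=x-y\}\big| .
\]
Thus $b_\ell$ is the density, with respect to the uniform distribution, of the pair $(y+s_\ell(t),y)$ for independent uniform $y$ and $t$.

\begin{lem}\label{rhs}
The average of $b_\ell$ over either variable equals $1$, and $\|b_\ell-\one\|_\square\le p^{-1/2}$. In particular, Theorem~\ref{stab} applies to $b_\ell$ with the given $\eta$.
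\end{lem}

\begin{proof}
The first assertion is immediate. The kernel $b_\ell-\one$ depends only on $x-y$, so the associated operator is diagonalized by the characters of $\Gamma$. It annihilates the trivial character. Hence $\|b_\ell-\one\|_\square$ is at most the largest of the numbers $|\E_t\,\omega(s_\ell(t))|$ over nontrivial characters $\omega$.

If $\omega$ is nontrivial on $\Z_p^2$, fix $g$ and $a$ and average over $z$. The result is zero or a normalized quadratic Gauss sum, whose modulus is $p^{-1/2}$. Otherwise $\omega$ is a nontrivial character of the factor $G$, and the average over $g$ vanishes.
\end{proof}

\emph{Step}~2: \emph{copies of the given tower.} Fix any order on $\Z_p^2$. Give $\Gamma$ the two lexicographic orders that compare first in $\Z_p^2$ and then in the corresponding order of $G$. The new grid is $G':=\Gamma^L$. Its horizontal order is lexicographic starting from the \emph{first} coordinate. Its vertical order is lexicographic starting from the \emph{last} coordinate.

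A \emph{copy} $\iota$ in layer $i\in[L]$ with label $v\in V_i$ is specified by
\[
x_{<i}\in\Gamma^{i-1},\quad y_{>i}\in\Gamma^{L-i},\quad\zeta\in\Z_p^2,\quad z\in\Z_p,\quad g\in G .
\]
With $\xi:=\zeta+(z,z^2+\kappa(v,g))$, it sends a box $I_1\times I_2$ of $G$ to $\iota(I_1\times I_2):=I_1'\times I_2'$, where
\begin{equation}\label{copy}
\begin{aligned}
I_1'&:=\{x_{<i}\}\times\big(\{\xi\}\times(I_1+g)\big)\times\Gamma^{L-i},\\
I_2'&:=\Gamma^{i-1}\times\big(\{\zeta\}\times I_2\big)\times\{y_{>i}\}.
\end{aligned}
\end{equation}
By the choice of the orders, $I_2'$ is a vertical interval and all translates of $I_1'$ are horizontal intervals. So $\iota$ maps boxes to boxes, and it preserves inclusion and disjointness. For $j\le h$, let $\cR'_j$ be the list of the images of the members of $\cR_j$ under all copies. Every vertex labels exactly $p|\Gamma|^L$ copies.

The difference $\xi-\zeta$ determines $z$ and $\kappa(v,g)$, and hence also $v$ and $g$. This gives the following two properties of a cell $(x,y)\in G'\times G'$.

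\smallskip
\textbf{(P1)} If $x_i-y_i=s_*(t)$ for some $t$, then $(x,y)$ lies in no box of layer $i$.

\smallskip
\textbf{(P2)} Let $x_i-y_i=s_v(z,g,a)$ with $v\in V_i$, and write $y_i=(\zeta,y')$. Let $\iota$ be the copy with label $v$ and data $(x_{<i},y_{>i},\zeta,z,g)$. Then the boxes of layer $i$ containing $(x,y)$ are exactly the images under $\iota$ of the boxes containing the cell $(y'+a,y')\in\cR_h$.

\medskip
\emph{Step}~3: \emph{the new cells.} For $e\in E$, let $e_i$ be the vertex of $e$ in $V_i$, and put $e_i:=*$ if there is none. Place the multigraph of Fact~\ref{exp} on the index set $\Theta$. Let $A'$ be the list of the vectors
\[
\big(s_{e_1}(t_1),\ldots,s_{e_L}(t_L)\big)\in G',
\]
where $e$ runs over $E$ and $(t_1,\ldots,t_L)$ runs over the $|\Theta|\Delta^{L-1}$ walks in this multigraph. Finally, let $\cR'_{h+1}$ be the list of the cells $(y+a',y)$ with $y\in G'$ and $a'\in A'$.

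\medskip
For $\cS\subset\cR'_1$ we write $u'(\cS)$ for the uncovered fraction of $\cR'_{h+1}$. We denote by $\cS_\iota\subset\cR_1$ the sublist corresponding to the part of $\cS$ in the copy $\iota$.

\begin{theo}\label{lifting}
For fixed $L$ and $\eta$, the above construction takes polynomial time and produces a tower of height $h+1$ such that:

\textbf{(i)} $|\cR'_{h+1}|\le L\Delta^{L-1}|\cR'_h|$.

\textbf{(ii)} If $T\subset V$ is a transversal, each member of $\cR'_{h+1}$ lies in a member of $\cR'_h$ that belongs to a copy with label in $T$.

\textbf{(iii)} For every $\cS\subset\cR'_1$ there is a random set $U\subset V$ with
\[
\E\frac{|U|}{|V|}=\E_\iota\,u(\cS_\iota)\quad\text{and}\quad u'(\cS)\ge\E\ins(U)-2L\eta,
\]
where $\iota$ is a uniformly random copy.
\end{theo}

\begin{proof}
The prime $p$ is polynomially bounded and $L,\Delta$ are constants, so all the lists can be written down in polynomial time. By (P2), a new cell coming from $e\in E$ lies, for each $v\in e$, in a member of $\cR'_h$ with label $v$. This proves (ii) and, since hyperedges are nonempty, also (T1). Property (T2) holds by construction. Assertion (i) follows from $|E|\le L|V|$ and
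\[
|\cR'_h|=|V|\,|\Gamma|^L|\Theta|,\qquad|\cR'_{h+1}|=|E|\,|\Gamma|^L|\Theta|\,\Delta^{L-1}.
\]

To prove (iii), let $\chi_i(x,y):=1$ if the cell $(x,y)$ lies in no member of $\cS$ from layer $i$, and $\chi_i(x,y):=0$ otherwise. By \eqref{copy}, the function $\chi_i$ depends only on $(x_{\le i},y_{\ge i})$. A cell is uncovered exactly when $\prod_i\chi_i=1$ there. For $\ell\in V_i\cup\{*\}$ put
\[
f_{i,\ell}(x,y):=b_\ell(x_i,y_i)\,\chi_i(x,y).
\]
Below, $\E_{x,y}$ denotes the uniform average over $G'\times G'$.

\smallskip
\emph{Removing the expander.} Fix $e\in E$, and let $u_e$ be the uncovered fraction of the new cells coming from $e$. We claim that
\begin{equation}\label{walk}
u_e\ge\E_{x,y}\prod_{i=1}^Lf_{i,e_i}-L\eta .
\end{equation}
Such a cell is generated by a uniform $y\in G'$ and an independent stationary walk $(t_i)$, through $x_i=y_i+s_{e_i}(t_i)$. Put $w^i:=(x_{\le i},y_{>i})\in G'$, so that $w^0=y$. The value of $\chi_i$ is a function of $(w^{i-1},t_i)$, and $w^i$ is obtained from $w^{i-1}$ by adding $s_{e_i}(t_i)$ to its $i$th coordinate.

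Work in $L^2(G'\times\Theta)$ with the uniform probability measure. Let $M_i$ be multiplication by $\chi_i$, viewed as a function of $(w,t)$ in this way. Let $T_i$ be composition with the bijection of $G'\times\Theta$ that adds $s_{e_i}(t)$ to the $i$th coordinate of $w$ and keeps $t$. Let $P$ and $J$ from Fact~\ref{exp} act on the variable $t$. By the Markov property, $u_e$ is the mean of the function
\[
M_1T_1P\,M_2T_2P\cdots M_{L-1}T_{L-1}P\,M_L\one .
\]
All these operators, as well as $J$, have norm at most one. Replacing every $P$ by $J$ therefore changes the mean by at most $(L-1)\eta$. After this replacement the $t_i$ are independent, and $(x,y)$ has density $\prod_ib_{e_i}(x_i,y_i)$. This verifies \eqref{walk}.

\smallskip
\emph{Returning to the nominal RHS.} Fix $i$, $\ell$, and $(x_{<i},y_{>i})$. As a function of $(x_i,y_i)$ we have $0\le f_{i,\ell}\le b_\ell$. Theorem~\ref{stab} and Lemma~\ref{rhs} provide a function of $(x_i,y_i)$ with values in $[0,1]$ that satisfies \eqref{model}. Doing this for every $(x_{<i},y_{>i})$ defines a function $\overline f_{i,\ell}$ of $(x_{\le i},y_{\ge i})$. These functions do not depend on any hyperedge.

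Fix $e\in E$ again, abbreviate $f_i:=f_{i,e_i}$ and $\overline f_i:=\overline f_{i,e_i}$, and put
\[
H_i:=\E_{x,y}\big[\overline f_1\cdots\overline f_i\,f_{i+1}\cdots f_L\big],\qquad0\le i\le L .
\]
To compare $H_i$ with $H_{i-1}$, condition on $(x_{<i},y_{>i})$. The factors with index $j<i$ then depend only on $y_{\le i}$, and those with index $j>i$ depend only on $x_{\ge i}$. Define
\[
\psi(y_i):=\E_{y_{<i}}\prod_{j<i}\overline f_j,\qquad
\phi(x_i):=\E_{x_{>i}}\prod_{j>i}f_j .
\]
Clearly $0\le\psi\le1$. By Lemma~\ref{rhs} we also have
\[
0\le\phi\le\E_{x_{>i}}\prod_{j>i}b_{e_j}(x_j,y_j)=1 .
\]
Hence the function $c(x_i,y_i):=\phi(x_i)\psi(y_i)$ belongs to $C$. The conditional values of $H_i$ and $H_{i-1}$ are $\langle c,\overline f_i\rangle$ and $\langle c,f_i\rangle$, respectively. So \eqref{model} yields $H_i\le H_{i-1}+\eta$. Together with \eqref{walk}, this gives
\begin{equation}\label{dense}
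u_e\ge\E_{x,y}\prod_{i=1}^L\overline f_{i,e_i}-2L\eta .
\end{equation}

\smallskip
\emph{Choosing the random set.} Pick $(x,y)$ uniformly. Then put each $v\in V_i$, $i\in[L]$, into $U$ independently with probability $\overline f_{i,v}(x,y)$. By (P1) we have $f_{i,*}=b_*(x_i,y_i)$, so the equality in \eqref{model} forces $\overline f_{i,*}=\one$. Thus the expectation in \eqref{dense} is the probability that $e\subset U$. Averaging over $e$ proves the inequality in (iii).

The equality in \eqref{model} also shows that $v\in V_i$ belongs to $U$ with probability $\E_{x,y}f_{i,v}$. This is the mean of $\chi_i$ when $x_{<i}$, $y_{>i}$, $y_i=(\zeta,y')$, and $t=(z,g,a)$ are independent and uniform, and $x_i=y_i+s_v(t)$. In this situation the copy $\iota$ in (P2) is uniform among the copies with label $v$, and $(y'+a,y')$ is an independent uniform member of $\cR_h$. So the probability equals the average of $u(\cS_\iota)$ over the copies with label $v$. Averaging over $v$ completes the proof.
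\end{proof}

\section{Inapproximability for Five or More Objectives}\label{hard}

We now iterate the lifting. Theorem~\ref{lifting}(i) keeps the ratios between the sizes of the levels bounded, which allows each new hypergraph to be chosen with constant parameters.

\begin{prop}\label{towers}
For every $h\ge1$ and $\delta\in(0,1)$ there are constants $\beta\in(0,1]$ and $\lambda\ge1$, and a polynomial-time algorithm that transforms a 3CNF formula $\varphi$ into a tower of height $h$ with $|\cR_h|\le\lambda|\cR_1|$, such that:

\textbf{(i)} If $\varphi$ is satisfiable, there is a ladder of size at most $\delta|\cR_1|$.

\textbf{(ii)} If $\varphi$ is unsatisfiable, then
\[
u(\cS)\ge\beta\Big(1-\delta-\frac{|\cS|}{|\cR_1|}\Big)\quad\text{for all }\cS\subset\cR_1 .
\]
\end{prop}

\begin{proof}
For $h=1$ take the trivial group and its only cell, with $\beta=\lambda=1$. Assume that the statement holds for $h$, and apply it with $\delta/2$ to get $\beta$, $\lambda$, and a tower. Put
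\[
\alpha:=\min\Big\{\frac{\delta}{2\lambda},\frac{\beta\delta}4\Big\}.
\]
Let $(V,E)$ be the $L$-layered hypergraph that Lemma~\ref{hyper} associates with the same formula $\varphi$. Apply Theorem~\ref{lifting} with $\eta:=\alpha/(2L^2)$. The resulting algorithm takes polynomial time, and $|\cR'_{h+1}|\le L\Delta^{L-1}\lambda|\cR'_1|$.

If $\varphi$ is satisfiable, take the old ladder in every copy. Add all members of $\cR'_h$ whose labels lie in the transversal from Lemma~\ref{hyper}(i). By Theorem~\ref{lifting}(ii) this is a ladder, and its size is at most
\[
\tfrac\delta2|\cR'_1|+\alpha|\cR'_h|\le\big(\tfrac\delta2+\alpha\lambda\big)|\cR'_1|\le\delta|\cR'_1| .
\]

If $\varphi$ is unsatisfiable and $\cS\subset\cR'_1$, averaging the induction hypothesis over the copies gives $\E_\iota u(\cS_\iota)\ge\beta(1-\delta/2-|\cS|/|\cR'_1|)$. Theorem~\ref{lifting}(iii) and Lemma~\ref{hyper}(ii) then imply
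\[
u'(\cS)\ge\frac1L\big(\E_\iota u(\cS_\iota)-\alpha\big)-\frac\alpha L
\ge\frac\beta L\Big(1-\delta-\frac{|\cS|}{|\cR'_1|}\Big).
\]
This is (ii) for height $h+1$, with $\beta/L$ in place of $\beta$.
\end{proof}

The case $h=2$ is of independent interest.

\begin{cor}\label{rect}
Fix $\delta\in(0,1/2)$. Given finitely many points in the plane and $n$ axis-parallel rectangles covering them, it is NP-hard to distinguish the case where at most $\delta n$ of the rectangles cover all points from the case where at least $(1-\delta)n$ of them are needed.
\end{cor}

We can now prove the main lower bound. Four objectives express the inclusion of rectangles, and the fifth one records the level in the tower.

\begin{theo}\label{five}
Fix $q\ge5$, rational numbers $\rho'\ge\rho>1$, and $K\ge1$. Given a finite set $Y\subset(0,\infty)^q$ and an integer $k$, it is NP-hard to distinguish between
\[
N_\rho(Y)\le k\qquad\text{and}\qquad N^c_{\rho'}(\conv Y)>Kk .
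\]
\end{theo}

\begin{proof}
Constant coordinates may be appended, so let $q=5$. Choose integers $B>6\rho'$ and $h\ge2$ with $\rho^h>6\rho'$, and a rational $\delta\in(0,1)$ with $1-\delta>12K\delta$. Given a formula $\varphi$, construct the tower of Proposition~\ref{towers} on a grid $G$, and put $n:=|G|$. Add a level $\cR_0$ consisting of the single box $G\times G$, called the \emph{root}.

Regard a member $R$ of $\cR_j$ as a rectangle $[a_1,a_2]\times[a_3,a_4]$ with corners in $[n]^2$, and associate with it the vector
\[
y(R,j):=\big(B^{a_1},\,B^{n-a_2},\,B^{a_3},\,B^{n-a_4},\,\rho^{h-j}\big).
\]
Let $Y$ be the set of these vectors, and put $k:=2\lfloor\delta|\cR_1|\rfloor$. All the numbers have polynomial length. If $R\supset R'$, the first four coordinates associated with $R$ are at most those associated with $R'$. Otherwise one of them is larger by a factor of at least $B$.

Let $\varphi$ be satisfiable. The vector of the root $\rho$-covers all vectors of levels $0$ and $1$. The vectors of a ladder $\rho$-cover all vectors of levels $2,\ldots,h$. The ladder of Proposition~\ref{towers}(i) is nonempty and has size at most $k/2$. Hence $N_\rho(Y)\le k$.

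Let $\varphi$ be unsatisfiable, and let $S$ be a convex $\rho'$-cover of $\conv Y$. By Carath\'eodory's theorem there is $S'\subset Y$ with $|S'|\le6|S|$ and $S\subset\conv S'$. Take a cell $R'\in\cR_h$. By the same theorem, some convex combination of at most six points of $S'$ lies below $\rho'y(R',h)$. One of these points, say $y(R,j)$, has weight at least $1/6$. Since all coordinates are positive,
\[
y(R,j)\le6\rho'\,y(R',h).
\]
The first four coordinates give $R\supset R'$, because $B>6\rho'$. The fifth one gives $j\ge1$, because $\rho^h>6\rho'$.

Using (T1), replace each point of $S'$ of level at least $1$ by a member of $\cR_1$ containing its box. We obtain $\cS\subset\cR_1$ with $|\cS|\le6|S|$ and $u(\cS)=0$. Proposition~\ref{towers}(ii) now yields
\[
6|S|\ge(1-\delta)|\cR_1|>12K\delta|\cR_1|\ge6Kk,
\]
as required.
\end{proof}

\begin{rem}\rm
In view of \eqref{chain}, Theorem~\ref{five} answers (Q1) negatively for $q\ge5$ unless $\mathrm P=\mathrm{NP}$. Taking $K=1$ and $\rho'=\rho^\gamma$ excludes any constant exponent $\gamma$ in (Q2). The set $\conv Y$ is the outcome set of a multiobjective linear program over a standard simplex, so the theorem also applies to convex covers in multiobjective linear programming. It applies to shortest paths and spanning trees as well, since $Y$ is the outcome set of a graph with two vertices and $|Y|$ parallel edges.
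\end{rem}

If no loss of accuracy is allowed, the level can be stored in the fourth coordinate.

\begin{cor}\label{exact}
For $q=4$ and every fixed rational $\rho>1$, it is NP-hard to approximate $N_\rho(Y)$ within any constant factor for explicitly listed $Y$.
\end{cor}

\begin{proof}
Take an instance from Corollary~\ref{rect}, and let $\tau\ge1$ be its optimal value. After subdividing the columns of the grid, we may assume that all coordinates lie in $[n]$ for some polynomially bounded $n$, and that the points have distinct abscissas. Fix an integer $B>\rho$. The function $\psi(a):=1+(\rho-1)(n-a)/n$ is strictly decreasing on $[n]$, with values in $[1,\rho)$.

Let $Y$ consist of the root vector $(1,1,1,\rho^2)$ and the vectors
\[
\big(B^{a_1},B^{n-a_2},B^{a_3},\rho\,\psi(a_4)\big),\qquad\big(B^{a},B^{n-a},B^{a'},\psi(a')\big)
\]
for the rectangles $[a_1,a_2]\times[a_3,a_4]$ and the points $(a,a')$, respectively. The root $\rho$-covers all rectangles and no point. A rectangle $\rho$-covers exactly the points that it contains, and no point $\rho$-covers another point. A point used in a cover can be exchanged for a rectangle containing it. Therefore $\tau\le N_\rho(Y)\le\tau+1$.
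\end{proof}

\section{Computation of Small Covers for Four Objectives}\label{algo}

We show here that any loss of accuracy removes the obstruction of Corollary~\ref{exact}. The reason is that a point covering a nondominated point is close to it in at least one coordinate. The problem therefore splits into three-dimensional ones, where the standard rounding of fractional covers by nets applies; cf.\ \cite{BG,ERS}. Fewer than four objectives are handled by appending constant coordinates. An \emph{antichain} is a set in which no two distinct points are comparable.

\begin{prop}\label{slabs}
Let $Y\subset(0,\infty)^4$ be a finite antichain, let $A\subset Y$, and let $\rho\ge1$ and $\sigma>1$. Denote by $\tau$ the least number of points of $Y$ needed to $\rho$-cover all points of $A$. Then one can compute in polynomial time at most
\[
16c_0(2+\log_\sigma\rho)\,\tau
\]
points of $Y$ that $\sigma\rho$-cover all points of $A$.
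\end{prop}

\begin{proof}
Assume that $A\ne\emptyset$, and put $Y(a):=\{y\in Y\mid y\le\rho a\}$. Solve the linear program of minimizing $\mu(Y)$ over weights $\mu\ge0$ on $Y$ subject to $\mu(Y(a))\ge1$ for all $a\in A$. Its value is at most $\tau$.

For each $j\in[4]$, sort $Y$ by the $j$th coordinate and cut it into \emph{$j$-slabs}. A new slab starts whenever the coordinate exceeds $\sigma$ times the first value of the current slab. Let $r$ be the largest number of $j$-slabs meeting a set $\{y\in Y\mid a_j\le y_j\le\rho a_j\}$, over $a\in A$ and $j\in[4]$. Then $r\le2+\log_\sigma\rho$. Put $\theta:=1/(4r)$.

In a $j$-slab $Z$, replace each of the other three coordinates of a point by $4^{m}$, where $m$ is its rank among the distinct values of that coordinate. For integers $m_i$ and $k_i$, the three inequalities $m_i\le k_i$ hold simultaneously if and only if $\sum_i4^{m_i-k_i}\le3$. Thus every set
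\begin{equation}\label{octant}
\{y\in Z\mid y_i\le\rho a_i\text{ for all }i\ne j\}
\end{equation}
is cut out by a half-space in $\R^3$. Fact~\ref{net} gives at most $c_0\mu(Z)/\theta$ points of $Z$ that meet all sets \eqref{octant} of weight at least $\theta$. Let $S$ be the union of these points over all slabs. Each point of $Y$ lies in four slabs, so $|S|\le16c_0r\tau$.

Now fix $a\in A$. Since $Y$ is an antichain, each $y\in Y(a)$ has a coordinate $j$ with $a_j\le y_j\le\rho a_j$. So $Y(a)$ is covered by at most $4r$ slabs, and some $j$-slab $Z$ satisfies $\mu(Z\cap Y(a))\ge\theta$. Then $S$ contains a point $y$ of the corresponding set \eqref{octant}. As $Z$ meets $Y(a)$, we also have $y_j\le\sigma\rho a_j$. Hence $y\le\sigma\rho a$.
\end{proof}

The next theorem answers (Q1) for four objectives. The outcome set is arbitrary and is accessed only through a fine cover, such as the one computed in \cite{PY}.

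\begin{theo}\label{four}
Let $Y\subset(0,\infty)^4$, $\rho\ge1$, and $\sigma>1$. Given a $\sigma$-cover $Y_0$ of $Y$, one can compute, in time polynomial in the length of $Y_0$, $\rho$, and $\sigma$, a $\sigma^3\rho$-cover of $Y$ with at most
\[
16c_0(3+\log_\sigma\rho)\,N_\rho(Y)
\]
points.
\end{theo}

\begin{proof}
After deleting dominated points, $Y_0$ is an antichain and still a $\sigma$-cover of $Y$. Replace each point of a smallest $\rho$-cover of $Y$ by a point of $Y_0$ that $\sigma$-covers it. This shows that $N_{\sigma\rho}(Y_0)\le N_\rho(Y)$. Apply Proposition~\ref{slabs} to $Y_0$, with $A=Y_0$ and with $\sigma\rho$ in place of $\rho$. It returns a $\sigma^2\rho$-cover of $Y_0$ of the stated size, and this is a $\sigma^3\rho$-cover of $Y$.
\end{proof}

For instance, take $0<\varepsilon\le1$, $\rho=1+\varepsilon$, and $\sigma=1+\varepsilon/8$. Then we obtain a $2\varepsilon$-Pareto set whose size is within an absolute constant factor of that of a smallest $\varepsilon$-Pareto set.

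It remains to answer (Q2). As in the three-objective case \cite{DY09}, we use the halving technique of Panigrahy and Vishwanathan \cite{PV}, whose short argument is included.

\begin{theo}\label{dual}
There is an absolute constant $\gamma$ such that, given a finite set $Y\subset(0,\infty)^4$ and $k\ge1$, one can compute in polynomial time a $\rho_k(Y)^\gamma$-cover of $Y$ with at most $k$ points.
\end{theo}

\begin{proof}
We may assume that $Y$ is an antichain with more than $k$ points. The function $d(y,y'):=\max_j\ln(y_j/y'_j)$ is nonnegative on $Y\times Y$ and satisfies the triangle inequality. Put $d(S,y):=\min_{s\in S}d(s,y)$, with $d(\emptyset,y):=\infty$. The number $\rho_k(Y)>1$ is a ratio of two coordinates. We try all such ratios and keep the best output with at most $k$ points, so we may treat $\rho_k(Y)$ as known. Let $r_i:=5^i\ln\rho_k(Y)$.

At stage $i$ the algorithm holds a set $S\subset Y$ for which there exists $O\subset Y$, unknown to the algorithm, such that
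\begin{equation}\label{inv}
2^i|O|\le k-|S|\quad\text{and}\quad d(S\cup O,y)\le r_i\ \text{ for all }y\in Y .
\end{equation}
For $i=0$ take $S=\emptyset$. Call $v\in Y$ \emph{reciprocal} if $d(w,v)\le r_i$ implies $d(v,w)\le r_i$ for all $w\in Y$. To pass to the next stage, add to $S$ a reciprocal point $v$ with $d(S,v)>2r_i$, and repeat as long as such a point exists.

Let us verify \eqref{inv} for $i+1$. Each added $v$ has a point $o_v\in O$ with $d(o_v,v)\le r_i$, and hence $d(v,o_v)\le r_i$. The points $o_v$ are distinct, since $o_v=o_{v'}$ for a later $v'$ would give $d(v,v')\le2r_i$. Delete them from $O$ to obtain $O_1$. For the enlarged $S$ we then have $2^i|O_1|\le k-|S|$, and every $y\in Y$ satisfies
\begin{equation}\label{alt}
d(S,y)\le2r_i\quad\text{or}\quad d(O_1,y)\le r_i .
\end{equation}

Call $o\in O_1$ \emph{far} if $d(S,o)>3r_i$. A far point is not reciprocal, so there is $w$ with $d(w,o)\le r_i<d(o,w)$. Then $d(S,w)>2r_i$, and \eqref{alt} gives $\pi(o)\in O_1$ with $d(\pi(o),w)\le r_i$. Thus $\pi(o)\ne o$ and $d(\pi(o),o)\le2r_i$.

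Choose a maximal family of pairwise disjoint pairs $(\pi(o),o)$, and let $O_2$ consist of their first entries. Then $|O_2|\le|O_1|/2$. For every far $o$, one of the points $o$ and $\pi(o)$ occurs in a chosen pair, and so $d(O_2,o)\le4r_i$. Combining this with \eqref{alt}, we get $d(S\cup O_2,y)\le5r_i$ for all $y$. This is \eqref{inv} for $i+1$.

Stop at the first $i$ with $2^i\ge48c_0$. Apply Proposition~\ref{slabs} to the set $A:=\{y\in Y\mid d(S,y)>r_i\}$ with $\rho=\sigma=\rho_k(Y)^{5^i}$. By \eqref{inv} it returns at most $48c_0|O|\le k-|S|$ points. Together with $S$, they form the required cover with $\gamma=2\cdot5^i$.
\end{proof}

\section{Concluding Remarks}\label{conc}

Assuming $\mathrm P\ne\mathrm{NP}$, questions (Q1) and (Q2) have positive answers exactly when there are at most four objectives. Both sides of the threshold have the same explanation. Relaxing the accuracy removes one coordinate from the covering problem. Three remaining coordinates admit nets of linear size, while four suffice to express the inclusion of rectangles. The stability of the epigraphical Pareto front shows that rectangles can carry hard covering problems on any fixed number of levels.

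Two matters are not settled here. First, for $q\ge5$ we exclude every constant, but we do not determine whether the bounds $O(\log N_\rho(Y))$ and $O(\log^*k)$ of \cite{DY09} have the optimal order of growth. Second, our algorithms concern ordinary covers. For convex covers with an arbitrarily small loss of accuracy, Theorem~\ref{five} and the results of \cite{DY08} leave only the case $q=4$ undecided.

\begin{thebibliography}{99}

\bibitem{ALMSS} S. ARORA, C. LUND, R. MOTWANI, M. SUDAN and M. SZEGEDY, \emph{Proof verification and the hardness of approximation problems}, J. ACM \textbf{45} (1998), 501--555.

\bibitem{BG} H. BR\"ONNIMANN and M. T. GOODRICH, \emph{Almost optimal set covers in finite VC-dimension}, Discrete Comput. Geom. \textbf{14} (1995), 463--479.

\bibitem{CLMP} M. J. C\'ANOVAS, M. A. L\'OPEZ, B. S. MORDUKHOVICH and J. PARRA, \emph{Subdifferentials and stability analysis of feasible set and Pareto front mappings in linear multiobjective optimization}, arXiv preprint, 2019.

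\bibitem{CG} T. M. CHAN and E. GRANT, \emph{Exact algorithms and APX-hardness results for geometric packing and covering problems}, Comput. Geom. \textbf{47} (2014), 112--124.

\bibitem{Ch} J. CHUZHOY, S. GUHA, E. HALPERIN, S. KHANNA, G. KORTSARZ, R. KRAUTHGAMER and J. NAOR, \emph{Asymmetric $k$-center is $\log^*n$-hard to approximate}, J. ACM \textbf{52} (2005), 538--551.

\bibitem{DY08} I. DIAKONIKOLAS and M. YANNAKAKIS, \emph{Succinct approximate convex Pareto curves}, Proc. 19th ACM-SIAM Symposium on Discrete Algorithms (2008), 74--83.

\bibitem{DY09} I. DIAKONIKOLAS and M. YANNAKAKIS, \emph{Small approximate Pareto sets for biobjective shortest paths and other problems}, SIAM J. Comput. \textbf{39} (2009), 1340--1371.

\bibitem{Di} I. DINUR, \emph{The PCP theorem by gap amplification}, J. ACM \textbf{54} (2007), Article 12.

\bibitem{DGKR} I. DINUR, V. GURUSWAMI, S. KHOT and O. REGEV, \emph{A new multilayered PCP and the hardness of hypergraph vertex cover}, SIAM J. Comput. \textbf{34} (2005), 1129--1146.

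\bibitem{ERS} G. EVEN, D. RAWITZ and S. SHAHAR, \emph{Hitting sets when the VC-dimension is small}, Inform. Process. Lett. \textbf{95} (2005), 358--362.

\bibitem{Fe} U. FEIGE, \emph{A threshold of $\ln n$ for approximating set cover}, J. ACM \textbf{45} (1998), 634--652.

\bibitem{Go} W. T. GOWERS, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. London Math. Soc. \textbf{42} (2010), 573--606.

\bibitem{GT} B. GREEN and T. TAO, \emph{The primes contain arbitrarily long arithmetic progressions}, Ann. of Math. \textbf{167} (2008), 481--547.

\bibitem{HRT} A. HERZEL, S. RUZIKA and C. THIELEN, \emph{Approximation methods for multiobjective optimization problems: A survey}, INFORMS J. Comput. \textbf{33} (2021), 1284--1299.

\bibitem{INW} R. IMPAGLIAZZO, N. NISAN and A. WIGDERSON, \emph{Pseudorandomness for network algorithms}, Proc. 26th ACM Symposium on Theory of Computing (1994), 356--364.

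\bibitem{KP} V. KOLTUN and C. H. PAPADIMITRIOU, \emph{Approximately dominating representatives}, Theoret. Comput. Sci. \textbf{371} (2007), 148--154.

\bibitem{Ma} J. MATOU\v{S}EK, \emph{Reporting points in halfspaces}, Comput. Geom. \textbf{2} (1992), 169--186.

\bibitem{MSW} J. MATOU\v{S}EK, R. SEIDEL and E. WELZL, \emph{How to net a lot with little: small $\varepsilon$-nets for disks and halfspaces}, Proc. 6th Symposium on Computational Geometry (1990), 16--22.

\bibitem{PT} J. PACH and G. TARDOS, \emph{Tight lower bounds for the size of epsilon-nets}, J. Amer. Math. Soc. \textbf{26} (2013), 645--658.

\bibitem{PV} R. PANIGRAHY and S. VISHWANATHAN, \emph{An $O(\log^*n)$ approximation algorithm for the asymmetric $p$-center problem}, J. Algorithms \textbf{27} (1998), 259--268.

\bibitem{PY} C. H. PAPADIMITRIOU and M. YANNAKAKIS, \emph{On the approximability of trade-offs and optimal access of web sources}, Proc. 41st IEEE Symposium on Foundations of Computer Science (2000), 86--92.

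\bibitem{Raz} R. RAZ, \emph{A parallel repetition theorem}, SIAM J. Comput. \textbf{27} (1998), 763--803.

\bibitem{RTTV} O. REINGOLD, L. TREVISAN, M. TULSIANI and S. VADHAN, \emph{Dense subsets of pseudorandom sets}, Proc. 49th IEEE Symposium on Foundations of Computer Science (2008), 76--85.

\bibitem{RV} E. ROZENMAN and S. VADHAN, \emph{Derandomized squaring of graphs}, Proc. APPROX-RANDOM 2005, Lecture Notes in Comput. Sci. \textbf{3624}, 436--447.

\bibitem{VY} S. VASSILVITSKII and M. YANNAKAKIS, \emph{Efficiently computing succinct trade-off curves}, Theoret. Comput. Sci. \textbf{348} (2005), 334--356.

\bibitem{Zh} Y. ZHAO, \emph{An arithmetic transference proof of a relative Szemer\'edi theorem}, Math. Proc. Cambridge Philos. Soc. \textbf{156} (2014), 255--261.

\end{thebibliography}
\end{document}
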